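# The topological types of properly embedded constant mean curvature surfaces in $\mathbb R^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which surfaces, of finite or infinite topological type, admit a proper embedding in $\mathbb R^3$ with nonzero constant mean curvature. In particular, there are embedded examples with three ends and any genus.

## 1. Introduction

A *CMC surface* is a connected surface without boundary in $\mathbb R^3$ with $H\equiv1$, where the unit sphere has $H=1$.

**Known obstructions.** Consider a properly embedded CMC surface of finite topology. If it is compact, it is a round sphere (Alexandrov [A]). It cannot have exactly one end (Meeks [Me]). If it has two ends, it is a Delaunay surface, hence an annulus (Korevaar–Kusner–Solomon [KKS]).

**Known examples.** Kapouleas [Ka] constructed CMC surfaces by gluing spheres and Delaunay pieces. Breiner and Kapouleas [BK] obtained many embedded ones, with finitely many genera for each number $k$ of ends. The genus of their examples, as recorded in [Kl], is $2k-5$, which is $1$ when $k=3$. The strongest previous result that I know is Kleene's theorem [Kl] that **every finite genus occurs with every finite number $k\ge4$ of ends**.

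Three-ended surfaces of genus zero are classified in [GKS]. Three-ended surfaces of arbitrary genus are known in the Alexandrov embedded class, which allows self-intersections (see the introduction of [MPP]). For infinite topology there are particular examples, such as periodic surfaces [La], but I know of no general existence theorem.

We prove that the three obstructions above are the only ones for orientable surfaces.

**Theorem A.** *A connected surface without boundary is homeomorphic to a properly embedded CMC surface in $\mathbb R^3$ if and only if it is orientable and at least one of the following holds:*

1. *it is a sphere or an open annulus;*
2. *it has at least three ends, possibly infinitely many;*
3. *it has infinite genus.*

This goes beyond [Kl] in two ways. It settles the remaining finite case, that of three ends, and it realizes every infinite topological type. The proof does not use the results of [Kl].

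For three ends we can also prescribe the forces of the ends, defined in §2. By [KKS], these determine the asymptotic necksizes and axis directions.

**Theorem B.** *Let $f_1,f_2,f_3$ be nonzero vectors with sum zero and pairwise angles greater than $60^\circ$. There is $\tau_1>0$, independent of the genus, such that for every $\tau\in(0,\tau_1)$ and every integer $g\ge0$ there is a properly embedded CMC surface of genus $g$ with exactly three ends, whose forces are $\tau f_1,\tau f_2,\tau f_3$.*

**Method and credit.** In §3 we prove a gluing theorem for arbitrary graphs. Its constants do not depend on the graph or on the ratios of the neck sizes, and it prescribes the force through each neck exactly. What remains is a discrete period problem, which we solve by monotonicity in §5.

Gluing along balanced graphs, solving modulo a substitute kernel, and translating necks relative to spheres are ideas from [Ka, BK]. The separation of Fourier modes on unduloids follows Mazzeo–Pacard [MP]. The normalization at the waist and the $r^2$ bound on necks are suggested by [Kl]. Adding an end of small necksize goes back to [MPP]. Breiner and Kapouleas [BK] observed that the $\tau\log(1/\tau)$ term in the Delaunay period permits angles of exactly $60^\circ$. We use that term to permit slightly smaller angles.

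## 2. Unduloids

In §§2–3, $C$ denotes absolute constants.

Let $X$ be an immersion with unit normal $N$, with the sign convention $\Delta X=-2HN$. The derivative of $2-2H$ under the variation $uN$ is $(\Delta+|A|^2)u$. The *force* [KKS] across a closed curve $\gamma$ with unit conormal $\nu$ is
$$\Phi=\frac1{2\pi}\int_\gamma\big(\nu+X\times(N\times\nu)\big)\,dl .$$
It is invariant under translations. For a compact domain $\Omega$ with outward conormal, Stokes' theorem gives
$$2\pi\,\Phi(\partial\Omega)=\int_\Omega(2-2H)N\,dA. \tag{2.1}$$
The force of an annular end is the force across a loop around it, with $\nu$ pointing towards the end.

For small $\lambda>0$, define $a<1/2$ by $a(1-a)=\lambda$. Put $e_r=(\cos\theta,\sin\theta,0)$. The unduloid of force $\lambda e_3$ is $X=r(s)e_r+h(s)e_3$, where
$$r''=r(1-2r^2-2\lambda),\qquad h'=r^2+\lambda,\qquad r(0)=a,\quad r'(0)=h(0)=0 .$$
We have $r'^2+h'^2=r^2$. The metric is $r^2(ds^2+d\theta^2)$ and the normal is $N=(h'e_r-r'e_3)/r$. With $k=h'/r\in(0,1]$,
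$$J:=r^2(\Delta+|A|^2)=\partial_s^2+\partial_\theta^2+q,\qquad q=2r^2+2\lambda^2/r^2=2k^2-4\lambda\le2 .$$
Since $(\log r)''=\lambda^2/r^2-r^2$, the derivatives of $\log r$ and of $N$ of each order are bounded independently of $\lambda$.

A *waist* is a circle where $r=a$. A *neck* is a piece $\mathcal A=[-s_*,s_*]\times S^1$ with $s_*\ge1$ on which $r\le1/8$. We use three elementary facts.

**(U1)** By Delaunay's roulette construction, the period $L(\lambda)$ is the perimeter of the ellipse with semi-axes $1/2$ and $\sqrt\lambda$. So $L$ is continuous and strictly increasing, $L>2$, and
$$L(\lambda)=2+2\lambda\log(1/\lambda)+O(\lambda).$$

**(U2)** On a neck, $C^{-1}ae^{|s|}\le r\le Cae^{|s|}$, and hence $\int q\,ds\le C$. Indeed,
$$|s|=\int_a^r\frac{dx}{\sqrt{(x^2-a^2)((1-a)^2-x^2)}}=\operatorname{arccosh}(r/a)+O(1).$$

**(U3)** Centre the piece between two consecutive waists at the origin. Then $hr'-rh'<0$ on this piece, so it is a radial graph $x\mapsto w_\lambda(\varphi)x$. Here $\varphi\in[\varphi_\lambda,\pi-\varphi_\lambda]$ is the polar angle of $x\in S^2$, and $\varphi_\lambda\to0$ as $\lambda\to0$. For fixed $\sigma>0$ and $m$, we have $w_\lambda=1+O(\lambda)$ in $C^m[\sigma,\pi-\sigma]$. This follows from smooth dependence for the ODE, started at the equator.

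Formula (2.1), Green's identity and $JN=0$ give the derivative of the force across the waist under the variation $uN$:
$$\Phi'(u)=\frac1{2\pi}\int_{s=0}(u_sN-uN_s)\,d\theta=\frac1{2\pi}\int_{s=0}\big(u_se_r+(1-2a)u\,e_3\big)\,d\theta .$$
The *low part* $u^{\rm low}$ of $u$ is its projection, for each $s$, to the span of $1,\cos\theta,\sin\theta$.

**Lemma 2.1.** *The following hold on every neck $\mathcal A$, for small $\lambda$.*

*(a) Given $f\in C^{0,1/2}(\mathcal A)$ and $y\in\mathbb R^3$, there is $u$, depending linearly on $(f,y)$, with $Ju=f$ and $\Phi'(u)=y$, such that*
$$u^{\rm low}(0,\theta)=\frac{y_3}{1-2a},\qquad u^{\rm low}_s(0,\theta)=2y\cdot e_r, \tag{2.2}$$
$$\|r^{-7/4}u\|_{C^{2,1/2}}\le C\big(\|r^{-7/4}f\|_{C^{0,1/2}}+a^{-7/4}|y|\big).$$

*(b) Suppose that $|Ju|\le\Lambda r^{5/2}$ on $\mathcal A$, that $|u|\le\Lambda r^2$ on $\partial\mathcal A$, and that $|u^{\rm low}|+|u_s^{\rm low}|\le\Lambda a^{5/2}$ at $s=0$. Then $|u|\le C\Lambda r^2$.*

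*Proof.* The operator $J$ preserves Fourier modes.

*Low modes.* These satisfy $u_m''+(q-m^2)u_m=f_m$ with $m=0,1$. By (U2) and Gronwall's inequality, the propagator from $s'$ to $s$ has norm at most $Ce^{|s-s'|}$. Let $\delta\in\{7/4,5/2\}$. If $|f_m|\le\Lambda r^\delta$ and the Cauchy data at $0$ are at most $\Lambda a^\delta$, then
$$|u_m|+|u_m'|\le C\Lambda a^\delta\Big(e^{|s|}+\int_0^{|s|}e^{|s|-t}e^{\delta t}dt\Big)\le C\Lambda r^\delta .$$
This proves both assertions for the low part. The data (2.2) give $\Phi'(u)=y$.

*High modes.* Since $q\le2<4$, the Dirichlet problem is coercive on functions with zero low part. In (a), solve it with zero boundary values.

For $u$ with zero low part, put $\Theta(s)=\|u(s,\cdot)\|_{L^2}$. Where $\Theta>0$,
$$\Theta''\ge(4-q)\Theta-\|Ju(s,\cdot)\|_{L^2}.$$
Suppose that $W,V>0$ satisfy $W''+(q-4)W\le-V$. If $\|Ju(s,\cdot)\|_{L^2}\le\Lambda V$, and $\Theta\le\Lambda W$ at $\pm s_*$, then $\Theta\le\Lambda W$ throughout. Otherwise the two differential inequalities contradict each other at the maximum of $\Theta/W$.

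A direct computation gives
$$\frac{(r^\delta)''}{r^\delta}+q=\delta+\delta(\delta-1)(1-k^2)+2k^2-2\delta r^2-(2\delta+4)\lambda .$$
This is at most $15/4$ for $\delta=7/4$, at most $4$ for $\delta=2$, and at least $17/4$ for $\delta=5/2$.

For (a), take $W=r^{7/4}$ and $V=W/4$, and then apply Schauder estimates on bands of unit length. For (b), take $W=r^2-r^{5/2}$ and $V=r^{5/2}/4$, and then apply local $L^2$-to-$L^\infty$ estimates, up to the boundary. ∎

## 3. A uniform gluing theorem

Let $G$ be a connected, locally finite, simple graph with all degrees at least $2$. A *junction* is a vertex of degree at least $3$, and we assume that there is one. A *chain* is a finite path whose interior vertices have degree $2$. A single edge is a chain.

Let $M(G)$ be the oriented surface obtained by taking a sphere with $\deg v$ holes for each vertex $v$ and gluing these along the edges.

A *flow* assigns a vector $F_e\in\mathbb R^3$ to each oriented edge, so that the vectors leaving each vertex sum to zero and $F_{\bar e}=-F_e$ for the reversed edge $\bar e$. A flow is constant along chains. It is *$\tau$-admissible* if $0<|F_e|\le\tau$ for all $e$, and any two vectors leaving a vertex make an angle of at least $45^\circ$. Put
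$$Y(F)=L(|F|)\,F/|F| .$$

**Theorem 3.1.** *There are absolute constants $\tau_0,K>0$ with the following property. Let $\tau\le\tau_0$. To each $\tau$-admissible flow $F$ on $G$ one can assign vectors $D_e=-D_{\bar e}$, each continuous in $F$ for the product topology, such that:*

*(i) For each chain $e_1,\dots,e_n$, we have $\big|\sum_i D_{e_i}-nY(F_{e_1})\big|\le K\tau$.*

*(ii) Suppose that there are points $p(v)\in\mathbb R^3$ with $p(v')-p(v)=D_{vv'}$ for all edges, and with $|p(v)-p(v')|>2+K\tau$ for all distinct nonadjacent vertices. Then $M(G)$ has a proper CMC embedding in which the force across the curve corresponding to $e$ is $F_e$.*

*Proof.* We decrease $\tau_0$ finitely many times.

### Step 1. The initial surface

Put $\lambda_e=|F_e|$ and $\omega_e=F_e/\lambda_e$, and let $a_e$ be the corresponding waist radius. Let $\varphi_e$ be the distance to $\omega_e$ on $S^2$. Sums over $e$ at a vertex run over the edges leaving it. For these edges, the caps $\{\varphi_e\le0.39\}$ are disjoint.

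Fix a smooth function $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. At a vertex $v$ put
$$\chi_e=\chi(10\varphi_e),\qquad\psi_v=1-\sum\chi_e,\qquad M_v=S^2\setminus\bigcup\{\varphi_e<\varphi_{\lambda_e}\}.$$
Immerse the *cell* $M_v$ by $X_v(x)=w_v(x)x$, where
$$w_v=w_{\lambda_e}(\varphi_e)\ \text{ if }\deg v=2,\qquad w_v=1+\sum\chi_e\,(w_{\lambda_e}(\varphi_e)-1)\ \text{ otherwise}.$$
Its boundary circles are waists, centred at the points $Y(F_e)/2$. Glue the cells abstractly along corresponding waists by translations. This gives $M=M(G)$, with a metric and an outward normal $N$.

The regions $\{\varphi_e\le1/10\}$ and $\{\varphi_{\bar e}\le1/10\}$ in adjacent cells form an exact unduloid neck $\mathcal A_e$. Let $M_v^+$ be the union of $M_v$ and its adjacent necks. Extend the function $r$ from the necks to $M$ by
$$r=\psi_v+\sum\chi_e\operatorname{dist}(X_v,\mathbb R\omega_e).$$
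Hölder norms on $M$ refer to $r^{-2}$ times the induced metric. On necks this is $ds^2+d\theta^2$.

### Step 2. The equation

The unknown $\xi=(u,t,c)$ consists of a function $u$ on $M$, a vector $t_e$ for each oriented edge, and a vector $c_v$ for each vertex. Put
$$X_v^\xi=X_v+uN+\sum\chi_et_e .$$
The two halves of each neck still fit together after a translation. So the mean curvature $H^\xi$ is a well-defined function on $M$. The force $\Phi_e^\xi$ across the waist of $\mathcal A_e$, in the direction of $e$, is also well defined. We solve $E(\xi)=0$, where
$$E(\xi)=\Big(r^2\big(2-2H^\xi+\psi_v\,c_v\cdot N\big),\ (\Phi_e^\xi-F_e)_e\Big).$$
The values of $E$ are pairs $\eta=(f,y)$ with $y_{\bar e}=-y_e$. We use the local norms
$$|\xi|_v=\|r^{-7/4}u\|_{C^{2,1/2}(M_v^+)}+\max_e|t_e|+|c_v|,$$
$$|\eta|_v=\|r^{-7/4}f\|_{C^{0,1/2}(M_v^+)}+\max_e a_e^{-7/4}|y_e|,$$
with maxima over the edges leaving $v$. Let $|\eta|_v^*$ be the maximum of $|\eta|_{v'}$ over $v$ and its neighbours.

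The term $E(0)$ vanishes on necks, and its force component is zero. By (U3),
$$|E(0)|_v\le C\tau,\qquad |E(0)|_v=0\ \text{ if }\deg v=2. \tag{3.1}$$
Write $E(\xi)=E(0)+E'\xi+Q(\xi)$, where $E'$ is the derivative at $0$. On a neck, $E'\xi=(Ju,\Phi'(u))$. For $|\xi|_v,|\tilde\xi|_v\le1/C$ we have
$$|Q(\xi)-Q(\tilde\xi)|_v\le C(|\xi|_v+|\tilde\xi|_v)\,|\xi-\tilde\xi|_v. \tag{3.2}$$

Away from the necks, (3.2) holds because the geometry is uniformly bounded. On a unit band of a neck around $s_0$, rescale by $r_0=r(s_0)$. Then $r^2H^\xi$ is $r_0$ times a function of the 2-jet of $u/r_0$, with uniformly bounded derivatives. Likewise $\Phi_e^\xi$ is $a_e$ times a uniformly smooth functional of the 1-jet of $u/a_e$ along the waist. Since $u/r_0$ has size $r_0^{3/4}|\xi|_v$, this proves (3.2). It also shows that on a neck the two components of $Q(\xi)$ are bounded by
$$C|\xi|_v^2\,r^{5/2}\qquad\text{and}\qquad C|\xi|_v^2\,a_e^{5/2}. \tag{3.3}$$

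### Step 3. An approximate right inverse

We construct a linear map $P$ with
$$|P\eta|_v\le C|\eta|_v^*,\qquad|E'P\eta-\eta|_v\le\tfrac18|\eta|_v^*. \tag{3.4}$$

Given $\eta=(f,y)$, solve on each neck by Lemma 2.1(a). Multiply the solution by $\chi(20\varphi_e)$ on one half of the neck and by $\chi(20\varphi_{\bar e})$ on the other, and extend by zero. This gives a function $u_1$ with
$$\eta-E'(u_1,0,0)=(f_1,0),$$
where $f_1=0$ on all the sets $\{\varphi_e\le1/20\}$.

On the cell $M_v$, regard $r^{-2}f_1$ as a function on $S^2$. Its $C^{0,1/2}(S^2)$ norm is at most $C|\eta|_v$. The matrix $\int_{S^2}\psi_v\,x\otimes x$ is uniformly positive definite, because $\psi_v=1$ on $\{0.2\le\varphi_e\le0.39\}$. Hence there are a unique $c_v$ and a unique $U$ orthogonal to the linear functions such that
$$(\Delta_{S^2}+2)U+\psi_v\,c_v\cdot x=r^{-2}f_1 .$$
They satisfy $|c_v|+\|U\|_{C^{2,1/2}(S^2)}\le C|\eta|_v$. Put
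$$t_e=U(\omega_e)\omega_e+\nabla U(\omega_e),\qquad U_0=U-\sum\chi_e\,t_e\cdot x .$$
Both $U_0$ and its gradient vanish at $\omega_e$. So its scale-invariant $C^{2,1/2}$ norm at distance $\varphi$ from $\omega_e$ is at most $C\varphi^2|\eta|_v$.

For small $\sigma>0$, and $\tau$ small depending on $\sigma$, define
$$u_2=\Big(1-\sum\chi(\varphi_e/\sigma)\Big)U_0,\qquad P\eta=(u_1+u_2,t,c).$$
The first estimate in (3.4) follows.

On $\{\varphi_e\le\sigma\}$, the variation $(u_2,t,c)$ is a translation. So $E'(u_2,t,c)$ vanishes there and has zero force component. On the rest of the cell, $X_v$ is $O(\tau)$-close to the round immersion in every $C^m$, with constants depending on $\sigma$. Replace $X_v$ by the round immersion, keeping the factor $r^2$. This changes $E'(u_2,t,c)$ by at most $C(\sigma)\tau|\eta|_v$ in the weighted norm, and the result is
$$r^2\Big[(\Delta_{S^2}+2)\Big(u_2+\sum\chi_et_e\cdot x\Big)+\psi_vc_v\cdot x\Big]=f_1-r^2\sum(\Delta_{S^2}+2)\big(\chi(\varphi_e/\sigma)U_0\big).$$
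Since $(\Delta_{S^2}+2)U_0=0$ on $\{\varphi_e\le1/20\}$, the last sum is supported in the annuli $\{\sigma\le\varphi_e\le2\sigma\}$. Its contribution to the weighted norm is at most $C\sigma^{2-7/4}|\eta|_v$. Fixing $\sigma$ small, and then $\tau_0$, gives (3.4).

### Step 4. Solving the equation

Put $T\eta=\eta-E(P\eta)$. By (3.2) and (3.4), if all local norms of $\eta$ and $\tilde\eta$ are below a small absolute constant, then
$$|T\eta-T\tilde\eta|_v\le\tfrac14|\eta-\tilde\eta|^*_v .$$
Let $d(v)$ be the graph distance from $v$ to the set of junctions. In the norm $\sup_v2^{d(v)}|\eta|_v$, the map $T$ is a $\frac12$-contraction near $0$. By (3.1), $T0$ has norm at most $C\tau$. So $T^n0$ converges to a fixed point $\eta$, at a rate independent of $F$. Then $\xi=P\eta$ satisfies
$$E(\xi)=0,\qquad|\xi|_v\le C\tau\,2^{-d(v)}. \tag{3.5}$$

Apply (2.1) to the cell $M_v$. Since $F$ is a flow,
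$$0=2\pi\sum F_e=-\int_{M_v}\psi_v\,(c_v\cdot N)\,N^\xi\,dA^\xi .$$
The matrix acting on $c_v$ in this integral is within $O(\tau)$ of $\int\psi_v\,x\otimes x$. Therefore $c_v=0$, and $H^\xi\equiv1$. Define
$$D_e=Y(F_e)+t_e-t_{\bar e}.$$
The $i$-th vertex of a chain of length $n$ has $d\ge\min(i,n-i)$. Summing (3.5) along the chain proves (i).

For continuity, note that on a given cell $PT^n0$ is smooth and involves only finitely many of the vectors $F_e$. It is obtained by finitely many operations: applying differential operators, multiplying by cutoffs, and solving the linear ODEs, coercive Dirichlet problems and equations on $S^2$ above. Identify the finitely many cells involved, for nearby values of these nonzero vectors, by a smooth family of diffeomorphisms. Each operation is then continuous in the $C^\infty$ topology, jointly in its data and in $F$. So the $t_e$-component of $PT^n0$ is continuous in $F$, and so is its uniform limit.

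### Step 5. Embeddedness

Under the hypothesis of (ii), the maps $p(v)+X_v^\xi$ fit together to give a CMC immersion of $M$ with the required forces. Its image is smooth by elliptic regularity. We show that it is injective.

*Each neck is embedded.* By (3.3) and (3.5), on a neck we have $|Ju|\le C\tau^2r^{5/2}$ and $|\Phi'(u)|\le C\tau^2a^{5/2}$. Near the waist $u=u_1$, so (2.2) holds with $y=\Phi'(u)$. Lemma 2.1(b) gives
$$|u|\le C\tau r^2, \tag{3.6}$$
however small $a$ is compared with $\tau$.

Suppose that $X+uN$ takes the same value at $(s,\theta)$ and $(\tilde s,\tilde\theta)$. Comparing distances to the axis and using (U2) gives $\big||s|-|\tilde s|\big|\le C$.

Since $h'\ge r|r'|$, we have $|h|\ge(r^2-a^2)/2$. By (3.6), wherever $r\ge2a$ the height of $X+uN$ has the sign of $s$. So if $s\tilde s<0$, one of the two points has $r<2a$, and then $|s|,|\tilde s|\le C$. In all cases $|s-\tilde s|\le C$.

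On a band of bounded length around $s$, the map $X/r(s)$ is uniformly bi-Lipschitz. To see this, use
$$|X-\tilde X|^2=(r-\tilde r)^2+(h-\tilde h)^2+4r\tilde r\sin^2\tfrac{\theta-\tilde\theta}2 .$$
On each side of the waist, $r$ and $h$ are monotone and $r'^2+h'^2=r^2$. If the band contains the waist, then $h'\ge\lambda\ge r(s)/C$ on it. The perturbation $uN/r(s)$ has Lipschitz constant $O(\tau)$ on the band. Hence the two points coincide.

*The remaining pairs of points.* Call the part of $M_v$ where all $\varphi_e\ge1/20$ the *body* of $v$. Bodies and necks cover $M$. The larger part of $M_v$ where all $\varphi_e\ge1/40$ is embedded, being $O(\tau)$-close in $C^1$ to the unit sphere about $p(v)$.

For an edge $e=vv'$, measure height by $(x-p(v))\cdot\omega_e$.

- The body of $v$ has height at most $\cos(1/20)+O(\tau)$.
- The part of $\mathcal A_e$ outside the larger part of $M_v$ has height at least $\cos(1/40)-O(\tau)$.
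- The body of $v'$ has height greater than $1$.

So the immersion is injective on the union of a body and an adjacent neck, and adjacent bodies are disjoint. Each body lies within $1+C\tau$ of its centre $p(v)$. Nonadjacent bodies are therefore disjoint if $K\ge2C$.

For small $\tau_0$, all centres are at least $1.99$ apart and adjacent centres are at most $2.01$ apart. We use the identity
$$|x+x'-y-y'|^2=|x-y|^2+|x-y'|^2+|x'-y|^2+|x'-y'|^2-|x-x'|^2-|y-y'|^2 .$$
It shows that the midpoint of an edge is at least $1.7$ from every centre other than its endpoints, and at least $0.9$ from every other midpoint. Each neck lies within $0.2$ of the midpoint of its edge. This excludes all other intersections.

Finally, the cells are compact, each lies within distance $2$ of its centre, and the centres are uniformly separated. So the embedding is proper. ∎

From now on we assume $K\tau_0\le10^{-3}$ and $L(\tau_0)\le2.001$.

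## 4. Three-ended networks of any genus

Call two nonzero vectors $f,f'$ of length less than $\tau$ *$\tau$-separated* if
$$|Y(f)-Y(f')|>2+3K\tau .$$
This is an open condition. Let $\alpha$ be their angle, and put $L=L(|f|)$ and $L'=L(|f'|)$. Then
$$|Y(f)-Y(f')|^2=(L-L')^2+4LL'\sin^2\tfrac\alpha2\ \ge\ (L+L')^2\sin^2\tfrac\alpha2. \tag{4.1}$$
So $\tau$-separation implies $\alpha>59^\circ$, and it holds whenever $\alpha\ge70^\circ$.

A *network* is a connected finite union of segments and three half-lines in $\mathbb R^3$, together called *strands*, with the following properties.

- Strands meet only at their endpoints, called *nodes*. Each node lies on at least three strands.
- The half-lines have distinct directions.
- Each oriented strand $S$ carries a force $f_S$ that is a positive multiple of its direction and changes sign with the orientation. The forces leaving each node sum to zero.

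A network is *$\tau$-separated* if any two forces leaving a node are $\tau$-separated.

The following observation shows why three ends are delicate. By balancing, each extreme point of the convex hull of the nodes carries a half-line. If the network contains a cycle, the hull is therefore a triangle, and at least two segments leave each corner. So some angle is at most $60^\circ$, the angle at which neighbouring unit spheres collide.

**Lemma 4.1.** *Let $f_1,f_2,f_3$ be as in Theorem B, with $|f_i|<1$. There is $\tau_1\in(0,\tau_0]$ such that, for all $\tau<\tau_1$ and all $g\ge0$, there is a $\tau$-separated network with first Betti number $g$ whose half-lines carry the forces $\tau f_i$.*

*Proof.* For $g=0$, take three half-lines from one point and use (4.1).

Let $g\ge1$. The triangle with side vectors $f_i$ has all angles less than $120^\circ$, so it has an interior Fermat point. Hence
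$$f_i=b_{i-1}-b_i\qquad(i \bmod 3),$$
where the $b_i$ make mutual angles of $120^\circ$ and $0<|b_i|<1$. Take an equilateral triangle with vertices $x_i$ such that $x_{i+1}-x_i=b_i/|b_i|$. Put $n=x_3-x_2$. For $1\le j\le g$, let $\ell_j$ be the line parallel to $n$ through $x_1+\frac jg(x_2-x_1)$.

For small $\epsilon>0$ we build a ladder. Two polygonal sides start at $x_1$, and the $j$-th segment of each ends on $\ell_j$. The directions and forces of these segments are given by
$$b_1-(j-1)\epsilon n\quad\text{(first side)},\qquad-b_3+(j-1)\epsilon n\quad\text{(second side)}.$$
Join the first side to the second by a rung along each $\ell_j$. Give this rung the force $\epsilon n$ if $j<g$, and the force $b_2-(g-1)\epsilon n$ if $j=g$. Attach half-lines with forces $f_1,f_2,f_3$ at $x_1$, at the end of the first side, and at the end of the second side, respectively. The forces balance at every node, and the first Betti number is $g$.

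As $\epsilon\to0$, the ladder converges to the equilateral triangle with $g-1$ parallel chords. The half-line at $x_i$ then points into the open cone opposite to the corner at $x_i$. So for small $\epsilon$ we have a network. Each limiting angle is either $60^\circ$ or at least $120^\circ$, and each $60^\circ$ angle has an arm on a side of the triangle.

Multiply all forces by $\tau$, and put $b=\frac12\min|b_i|$. Choose $\epsilon=\epsilon(\tau,g)$ so small that:

- all forces have length less than $\tau$;
- all angles are at least $\pi/3-\tau$;
- the forces on the two sides and on the last rung have length at least $b\tau$.

At an angle near $60^\circ$, (4.1) and (U1) give
$$|Y(f)-Y(f')|\ge\big(2+L(b\tau)\big)\frac{1-\tau}2\ge2+b\tau\log(1/\tau)-O(\tau).$$
The implied constant depends only on $b$. So this exceeds $2+3K\tau$ for all $\tau$ below a threshold independent of $g$. The other angles exceed $70^\circ$. ∎

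## 5. From networks to surfaces

Let $\mathcal N$ be a network, regarded as an abstract graph, and call its half-lines *rays*. Choose one ray, the *root*, and call it the *parent* of the other two. We enlarge the graph by two kinds of move.

- **Branch.** Attach a new ray at a point of an existing ray, which becomes its parent.
- **Bridge.** Take a ray and its parent, and a point on each. Join these points to a new node by two arcs, called *legs*, and attach a new ray at that node. Its parent is the first of the two rays.

Each attachment point lies beyond all earlier ones on the same ray, and attachment points do not accumulate. The *strands* are the rays, the legs and the segments of $\mathcal N$. A ray remains a single strand when something is attached to it. Rays are oriented outwards, and legs towards their new node.

**Proposition 5.1.** *Let $\mathcal N$ be $\tau$-separated, with $\tau\le\tau_0$. Let $\Gamma$ be obtained from it by a finite or infinite sequence of moves. If there is at least one move, assume that the half-lines of $\mathcal N$ make angles of $120^\circ$. Then $M(G)$ has a proper CMC embedding for some subdivision $G$ of $\Gamma$. If there are no moves, the forces of its ends are those of the half-lines of $\mathcal N$.*

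### 5.1. Plan of the proof

Stage $0$ treats $\mathcal N$, and stage $j\ge1$ treats the $j$-th move. Strands created at the current stage are *new*, and earlier ones are *old*. Stage $j$ produces:

- a subdivision $G_j\supset G_{j-1}$ of the graph obtained after $j$ moves;
- a closed ball $B_j$ about $0$ in a Euclidean space $Z_j$, possibly of dimension zero;
- a flow $F^j(z_j)$ on $G_j$, affine in $z_j\in B_j$ and extended by zero to later edges;
- a scale $R_j$ and a tolerance $\beta_j>0$.

We require
$$R_{j+1}\ge4R_j,\qquad\sup|F^i|\le2^{-i}\beta_j\quad\text{for }i>j. \tag{5.1}$$
The final graph is $G=\bigcup G_j$, and the final flow is $F(z)=\sum_jF^j(z_j)$ for $z\in\prod B_j$. By (5.1), $F$ is within $\beta_j$ of $F^0+\dots+F^j$. Far out on each ray of $G_j$, this partial sum will be a constant independent of $z$. We call it the *current force* of the ray.

At stage $j$ we ensure the three properties below, for all $z$ and all later choices obeying (5.1). In (b) and (c), $D$ is given by Theorem 3.1 for the final flow. These two properties are asserted whenever that flow is $\tau$-admissible, which follows once (a) holds at every stage.

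**(a)** On $G_j$ we have $0<|F_e|<\tau$. Any two forces along one strand make an angle less than $1^\circ$. Any two edges leaving a vertex carry $\tau$-separated forces.

**(b)** If $Z_j\ne0$, the period $\Pi_j(z)\in Z_j$ defined in §5.4 satisfies $\Pi_j(z)\cdot z_j>0$ whenever $z_j\in\partial B_j$.

**(c)** Suppose that $D_{vv'}=p(v')-p(v)$ for all edges. Then $|p(v)-p(v')|>3$ whenever $v$ and $v'$ lie on disjoint strands of $G_j$, at least one of which is new.

### 5.2. The model of a stage

At stage $0$, the model is $\mathcal N$, translated so that a node $v_0$ is at the origin. Let $Z_0$ be the space of $\mathbb R^3$-valued flows $(z_S)$ supported on its segments, with inner product $\sum_Sz_S\cdot z'_S$.

At stage $j\ge1$, let $f_S$ be the current force of an old ray $S$, and let $\omega_S$ be its direction. We maintain the following open condition, which holds initially.

**(∗)** Each ray makes an angle less than $130^\circ$ with its parent. No two of the $\omega_S$ are equal or opposite. None of them lies on the shorter great-circle arc between two others.

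Model an old ray $S$ by the half-line $[0,\infty)\omega_S$, and an old bounded strand by the point $0$. Call a unit vector *generic* if it lies on no great circle through two of the $\omega_S$.

*Branch on a ray of direction $\omega$.* Choose a generic $\omega_*$ whose angle with $\omega$ lies in $(80^\circ,100^\circ)$. Model the new ray by $\omega+[0,\infty)\omega_*$, with model force $f_S=\omega_*$. By genericity it avoids the origin and all other old rays. Put $Z_j=0$.

*Bridge between rays of directions $\omega,\omega'$, at angle $\alpha<130^\circ$.* For a unit vector $\omega_*$ and $\mu>0$, put
$$x_*=\tfrac12(\omega+\omega')+\mu\omega_* .$$
Model the two legs and the new ray by $[\omega,x_*]$, $[\omega',x_*]$ and $x_*+[0,\infty)\omega_*$. Give them the model forces
$$\frac{x_*-\omega}{2\mu},\qquad\frac{x_*-\omega'}{2\mu},\qquad\omega_*,$$
which balance at $x_*$.

First let $\omega_*$ bisect $\omega$ and $\omega'$, and choose $\mu$ so that the triangle $\omega x_*\omega'$ has base angles $3\alpha/8$. Each leg makes angles $90^\circ\pm\alpha/8$ with its old ray. The legs make the angle $180^\circ-3\alpha/4$ with each other, and obtuse angles with the new ray. All these angles exceed $70^\circ$. The new strands lie in the sector spanned by $\omega$ and $\omega'$, and avoid the origin. By (∗), they meet old rays only at the two attachment points, and $\omega_*$ is not an old direction. Now perturb $\omega_*$ to a generic vector, preserving the angle bounds and the disjointness.

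Put $Z_j=\mathbb R^3$. Set $z_S=z_j$ on the first leg and $z_S=-z_j$ on the second.

At any stage, set $z_S=0$ on strands where it has not been defined. In every model the half-lines have distinct directions. So there is $\kappa>0$ such that
$$|x-x'|\ge\kappa\,(2+|x|+|x'|) \tag{5.2}$$
whenever $x$ and $x'$ lie on the models of two disjoint strands, at least one of which is new.

### 5.3. The graph and the flow

The remaining choices are made in this order: $B_j$ small, an accuracy $\delta>0$ small, a strength $\epsilon>0$ small, $R=R_j$ large, and $\beta_j$ small. The strength is not used at stage $0$.

Define the *step vectors*
$$Y_S(z_j)=\begin{cases}Y(f_S+z_S)&\text{if }j=0,\\ 2(f_S+z_S)/|f_S+z_S|&\text{if }j\ge1\text{ and }S\text{ is new},\\ Y(f_S)&\text{if }S\text{ is an old ray},\\ 0&\text{if }S\text{ is an old bounded strand}.\end{cases}$$
Divide a new bounded strand of model length $l_S$ into $\lceil Rl_S/|Y_S(0)|\rceil$ edges, and a new ray into infinitely many edges. Make an attachment to an old ray $S$ at its vertex number $\lceil R/|Y_S(0)|\rceil$. For large $R$ this vertex lies beyond all earlier attachments, in the part of $S$ that carries its current force.

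At stage $0$, put $F^0=f_S+z_S$ on $S$. At stage $j\ge1$, put $F^j=\epsilon(f_S+z_S)$ on each new strand $S$. To make $F^j$ a flow, bring the force leaving each attachment point to that point along a simple path in $G_{j-1}$ coming from infinity on the root.

Then $\sup|F^j|=O(\epsilon)$, independently of $R$. Among the old rays only the root changes its current force, by $-\epsilon\omega_*$. Small $\epsilon$ and large $R$ therefore preserve (∗) and (5.1).

*Property (a).* At stage $0$ it holds for small $B_0$ and $\beta_0$, by openness. At a later stage it is inherited for old strands and for pairs of old edges. On each new strand $F^j$ is a small nonzero constant, and at each new junction the model angles exceed $70^\circ$. So (a) holds for small $B_j$, $\epsilon$ and $\beta_j$.

*The basic estimate.* Given $\delta$, we can choose $\epsilon$, $R$ and $\beta_j$ so that the first $m$ edges $e_1,\dots,e_m$ of any strand $S$ of $G_j$ satisfy
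$$\Big|\sum_{i\le m}D_{e_i}-mY_S(z_j)\Big|\le\delta\,(m+R). \tag{5.3}$$

For an old bounded strand this holds for large $R$, since $|D_e|\le3$. For any other strand, cut the path into chains at the junctions of the final graph. At most $j$ cuts come from stages up to $j$. An attachment of stage $i>j$ has vertex number at least $R_i/3\ge(i-j)R$, so at most $m/R$ cuts come from later stages. Theorem 3.1(i) gives
$$\Big|\sum D_{e_i}-\sum Y(F_{e_i})\Big|\le(1+j+m/R)K\tau .$$

On a new strand, $F$ is within $\beta_j$ of $F^j$. For $j\geq 1$, also $Y(\epsilon(f_S+z_S))\to Y_S(z_j)$ uniformly as $\epsilon\to0$. On an old ray, $F$ is within $O(\epsilon)+\beta_j$ of $f_S$, except on finitely many edges fixed at the previous stage. Since $Y$ is bounded, and continuous away from $0$, (5.3) follows.

### 5.4. Property (b)

At stage $0$, let $\Pi_0$ be the orthogonal projection of $\big(R^{-1}\sum_{e\in S}D_e\big)_S$ to $Z_0$, where $S$ runs over the segments. It vanishes exactly when $D$ sums to zero around all cycles of $G_0$.

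For a bridge, let $\Pi_j$ be $R^{-1}$ times the sum of $D$ along the following closed walk. Go out along the first old ray and the first leg. Return along the second leg and the second old ray. Close up by a path in $G_{j-1}$ chosen independently of $R$.

The corresponding polygons in the model close up. So in both cases (5.3) gives
$$\Pi_j\cdot z_j=\sum_{S\text{ new, bounded}}\frac{l_S}{|Y_S(0)|}\big(Y_S(z_j)-Y_S(0)\big)\cdot z_S+O(\delta+R^{-1}), \tag{5.4}$$
where the implied constant is fixed before $\delta$ is chosen.

For nonzero vectors $f,\tilde f$ at angle $\vartheta$ and positive numbers $l,\tilde l$,
$$\Big(\tilde l\frac{\tilde f}{|\tilde f|}-l\frac f{|f|}\Big)\cdot(\tilde f-f)=(\tilde l-l)(|\tilde f|-|f|)+(1-\cos\vartheta)(l|\tilde f|+\tilde l|f|).$$
So every summand in (5.4) is nonnegative. At stage $0$, a summand is positive unless $z_S=0$, because $L$ is strictly increasing. For a bridge, a summand is positive unless $z_j$ is parallel to that leg, and the two legs are not parallel.

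The sum therefore has a positive minimum on $\partial B_j$, independent of $\delta$, $\epsilon$ and $R$. Small $\delta$ and large $R$ give (b).

### 5.5. Property (c)

Normalize $p(v_0)=0$, and put $\delta'=\max_{S,\,z_j\in B_j}|Y_S(z_j)-Y_S(0)|$.

The initial vertices of old strands are at graph distance from $v_0$ bounded independently of $R$. The initial vertex of a new strand is reached from one of these, or from $v_0$, by following boundedly many strands for $O(R)$ edges each. Apply (5.3) along these strands and then along $S$.

It follows that for each vertex $v$ of a strand $S$ of $G_j$, there is a point $x$ on the model of $S$ with
$$|R^{-1}p(v)-x|\le C_j(\delta'+\delta+R^{-1})(1+|x|).$$
Here $C_j$ depends only on the model and on $G_{j-1}$. Choose $B_j$, $\delta$ and $R$ so that $C_j(\delta'+\delta+R^{-1})\le\kappa/2$ and $\kappa R>3$. Then (5.2) gives $|p(v)-p(v')|\ge\kappa R>3$ for the pairs in (c). This completes stage $j$.

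### 5.6. Conclusion of the proof

By (a), $F(z)$ is $\tau$-admissible for every $z$ in the compact convex set $\prod B_j$. It is continuous in $z$ by (5.1), so each $\Pi_j$ is continuous. Put $\Pi_j=0$ when $Z_j=0$, and let $\pi_j$ be the nearest-point projection onto $B_j$. By the Schauder–Tychonoff theorem, the map
$$z\mapsto\big(\pi_j(z_j-\Pi_j(z))\big)_j$$
has a fixed point $z$. If $Z_j\neq0$ and $z_j\in\partial B_j$, then $\Pi_j(z)$ is a nonpositive multiple of $z_j$, contrary to (b). Hence $\Pi_j(z)=0$ for all $j$.

The cycles of $G_0$ and the closed walks of the bridges generate $H_1(G)$. So there are points $p(v)$ with $p(v')-p(v)=D_{vv'}$ for all edges.

It remains to check that $|p(v)-p(v')|>2+K\tau$ for distinct nonadjacent vertices. If they lie on disjoint strands, this is (c), at the stage of the later strand.

Along a path within one strand, (a) and Theorem 3.1(i) show that every $D_e$ is within $0.04$ of $2\omega$, where $\omega$ is the direction of the force on the first edge. So nonadjacent vertices of one strand are at least $3.9$ apart.

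Finally, suppose that $v$ and $v'$ are $m\ge1$ and $n\ge1$ edges from a common vertex, along two different strands. The two initial forces make an angle greater than $59^\circ$, so
$$|p(v)-p(v')|\ge(m+n)(2\sin29.5^\circ-0.04)\ge0.94\,(m+n).$$
This suffices if $m+n\ge3$. If $m=n=1$, then $\tau$-separation and Theorem 3.1(i) give
$$|p(v)-p(v')|>2+3K\tau-2K\tau=2+K\tau .$$

Theorem 3.1(ii) now gives the embedding. If there are no moves, the forces on the rays are those of $\mathcal N$, because $z_0$ vanishes there. ∎

## 6. Proofs of the theorems

**Proof of Theorem B.** Rescale so that $|f_i|<1$. Apply Lemma 4.1, and then Proposition 5.1 with no moves. ∎

**Proof of Theorem A.** A properly embedded surface in $\mathbb R^3$ is orientable. If it has finite genus and at most two ends, it has finite topology. If it is also CMC, it is then a sphere or an annulus by [A, Me, KKS]. This proves necessity. The round sphere and the cylinder realize case 1.

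For the other cases we use the Kerékjártó–Richards classification [R]. A connected orientable surface is determined up to homeomorphism by its genus and by the pair $(\mathcal E,\mathcal E')$. Here $\mathcal E$ is its space of ends, which is compact, metrizable and totally disconnected, and $\mathcal E'$ is the closed subset of nonplanar ends. The genus is infinite exactly when $\mathcal E'\neq\emptyset$.

If $G$ subdivides $\Gamma$, then the genus of $M(G)$ is the first Betti number of $\Gamma$, and its ends are those of $\Gamma$. An end is nonplanar exactly when each of its neighbourhoods in $\Gamma$ contains a cycle. By Proposition 5.1, it suffices to produce the given invariants by moves, starting from a network of Lemma 4.1 with $|f_1|=|f_2|=|f_3|$.

*The start.* If $\mathcal E'=\emptyset$, the genus $g$ is finite and $\mathcal E$ has at least three points. Start with the network of first Betti number $g$. Let $\mathcal P_0$ be a partition of $\mathcal E$ into three nonempty clopen sets, and assign one ray to each.

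If $\mathcal E'\ne\emptyset$, start with the network of first Betti number $0$. Put $\mathcal P_0=\{\mathcal E\}$ and assign all three rays to $\mathcal E$.

Choose partitions $\mathcal P_1,\mathcal P_2,\dots$ of $\mathcal E$ into nonempty clopen sets, with mesh tending to zero, each obtained from the previous one by splitting at most one set in two.

*The moves.* We proceed in rounds. After round $n$, the rays will be partitioned into nonempty groups indexed by the sets $U\in\mathcal P_n$. Each group will be connected under the parent relation, and will be a single ray if $U\cap\mathcal E'=\emptyset$. Round $n+1$ has two steps.

1. Suppose that $U$ splits into $U'$ and $U''$, named so that $U'$ meets $\mathcal E'$ if $U$ does. Branch on a ray in the group of $U$. Assign the old group to $U'$ and the new ray to $U''$.
2. For each $U\in\mathcal P_{n+1}$ meeting $\mathcal E'$, branch on a ray of its group and add the new ray to the group. Then bridge every ray–parent pair now in the group, and add the resulting rays to the group.

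These steps preserve the stated properties. Let $\Gamma$ be the resulting graph.

*Its ends.* Truncate each ray present after round $n$ at a point beyond all attachments made so far and before all later ones. This gives compact subsets $\Gamma_n$ of $\Gamma$. We may choose the truncation points so that the $\Gamma_n$ increase and exhaust $\Gamma$.

For $U\in\mathcal P_n$, let $\Gamma_{n,U}$ consist of the tails of the rays in its group, together with all later strands created for subsets of $U$. Each move involves only one group, so these sets partition $\Gamma\setminus\Gamma_n$ into open subsets.

Each $\Gamma_{n,U}$ is connected. Indeed, every later strand in it is connected to one of the tails. If there is more than one tail, then $U$ meets $\mathcal E'$, and round $n+1$ joins the tails.

So the components of $\Gamma\setminus\Gamma_n$ correspond to the members of $\mathcal P_n$, compatibly with inclusion. The end space of $\Gamma$ is therefore $\varprojlim\mathcal P_n\cong\mathcal E$.

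If $U$ misses $\mathcal E'$, only branch moves occur in $\Gamma_{n,U}$, so it is a tree. If $U$ meets $\mathcal E'$, some pair of rays in it is bridged in both round $n+1$ and round $n+2$, so it contains a cycle. Since $\mathcal E'$ is closed, the nonplanar ends are exactly the points of $\mathcal E'$.

Finally, if $\mathcal E'=\emptyset$ there are no bridges, so the genus is $g$. Otherwise the genus is infinite. ∎
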